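# Hilbertian fields and the non-linearity of free pro-p groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Galois extensions that preserve Hilbertianity after every base change: they are exactly those whose group contains no non-abelian free pro-$p$ subgroup, for any $p$. We then prove, for all $n$ and $p$, that a non-abelian free pro-$p$ group does not embed continuously in $\mathrm{GL}_n$ over any commutative profinite ring. This answers Problem 14.42 of the Kourovka Notebook. Consequently, over a Hilbertian field, every intermediate field of the extension cut out by all $n$-dimensional Galois representations over such rings is Hilbertian.

## 1. Introduction

A field $K$ is *Hilbertian* if every irreducible $f\in K[T,X]$, separable and of positive degree in $X$, has infinitely many irreducible specializations $f(a,X)$ with $a\in K$. Bary-Soroker [BS] showed that it suffices to test absolutely irreducible $f$. The underlying question is which fields are Hilbertian, and in particular which algebraic extensions of a Hilbertian field remain so.

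The known answers are sufficient conditions. They include Kuyk's theorem on abelian extensions [FJ, 16.11.3], Haran's diamond theorem [Ha], and the criterion of Bary-Soroker, Fehm and Wiese [BFW] for towers whose steps are abelian or products of simple groups. The last paper, extending Thornhill [Th], deduces that all intermediate fields of the extension cut out by a family $\rho_\ell:\mathrm{Gal}(K)\to \mathrm{GL}_n(\overline{\mathbb Q}_\ell)$, one for each prime $\ell$, are Hilbertian. This settled Jarden's conjecture on torsion fields of abelian varieties.

Our first theorem says exactly when a statement like Jarden's conjecture holds.

**Theorem A.** *For a Galois extension $N/k$ of an arbitrary field $k$, the following are equivalent.*

1. *For every Hilbertian field $K\supseteq k$, every field between $K$ and $KN$ is Hilbertian.*
2. *For no prime $p$ does $\mathrm{Gal}(N/k)$ have a closed non-abelian free pro-$p$ subgroup.*

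Condition (2) holds, for example, for torsion groups and for groups satisfying a nontrivial law. Theorem A does not replace the diamond theorem or the tower criterion, whose hypotheses are not stable under base change.

For Galois representations, Theorem A leads to a long-standing problem of group theory: is a non-abelian free pro-$p$ group linear over a commutative profinite ring? See [KN, Problem 14.42] and [LS]. A negative answer was known in the following cases:

- $n=2$ and $p>2$, by Zubkov [Zu];
- $n=2$ and rings of characteristic a power of $2$, by Ben-Ezra and Zelmanov [BZ];
- all $n$ over a local field, by Barnea and Larsen [BL].

Zelmanov announced the case where $p$ is sufficiently large in terms of $n$; see the introduction of [BZ]. Even $n=p=2$ was left open there. We settle all cases.

**Theorem B.** *Let $F$ be the free pro-$p$ group of rank two and let $n\ge1$. There is an element $1\ne w\in F$ killed by every continuous homomorphism $F\to\mathrm{GL}_n(\Lambda)$, for every commutative profinite ring $\Lambda$. In particular, $\mathrm{GL}_n(\Lambda)$ has no closed non-abelian free pro-$p$ subgroup.*

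Golod–Shafarevich pro-$p$ groups contain non-abelian free pro-$p$ subgroups [Ze], so they too are not linear over any commutative profinite ring.

**Theorem C.** *Let $K$ be Hilbertian and fix $n$. Let $\rho_i:\mathrm{Gal}(K)\to\mathrm{GL}_n(\Lambda_i)$ be any family of continuous representations over commutative profinite rings. Then every extension of $K$ inside the fixed field of $\bigcap_i\ker\rho_i$ is Hilbertian.*

*Proof.* The Galois group of this fixed field over $K$ is a closed subgroup of $\mathrm{GL}_n(\prod_i\Lambda_i)$. Apply Theorems A and B. ∎

This contains the theorem of [BFW] on $\ell$-adic families. It also allows arbitrarily many representations for each prime, universal deformation rings, and coefficients of positive characteristic. Applied to Tate modules, it proves the analogue of Jarden's conjecture for Drinfeld modules of every rank over every Hilbertian field.

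**Methods.** Theorem A develops Haran's wreath product method [Ha]. As in [BS], one specializes many independent copies of a single cover.

For Theorem B we pass to a counterexample with minimal trace ring, which is Zariski dense in a simple algebraic group. The Razmyslov–Schelter trace argument from the theory of polynomial identities (see [Ro]) shows that the completed group algebra realizes a nonzero ideal of scalars on the root spaces. Our use of trace fields of the adjoint representation follows Pink [Pi]. We then make successive approximations, as Zubkov did, but along a conjugacy class rather than in the group. This removes the trivial composition factors of the Lie algebra from the problem. The outcome contradicts the Golod–Shafarevich inequality.

Subgroups and homomorphisms of profinite groups are understood to be closed and continuous.

## 2. Proof of Theorem A

**Proposition 2.1.** *Let $K$ be Hilbertian, let $N/K$ be Galois, and let $M$ be a non-Hilbertian intermediate field. Then an open subgroup of $\mathrm{Gal}(N/K)$ maps onto an infinitely iterated wreath product*
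$$W=\varprojlim_j\, Q_j\wr\cdots\wr Q_1\wr Q_0$$
*of nontrivial transitive permutation groups of bounded degree.*

*Proof.* Choose an irreducible $f\in M[T,X]$, monic and separable in $X$, and a finite set $\Sigma\subset M$, such that $f(a,X)$ is separable and reducible over $M$ for all $a\in M\setminus\Sigma$. Finite extensions of $K$ are Hilbertian, so we may assume $f\in K[T,X]$.

Let $E$ be the constant field of the splitting field of $f$ over $K(T)$. It is finite and Galois over $K$. Replacing $K$ by $M\cap E$, we may assume that $M$ and $E$ are linearly disjoint over $K$. Let $A$ be the Galois group of $f$ over $E(T)$, which is also its group over $\overline K(T)$.

The group of $f$ over $M(T)$ is transitive on the roots and has order $|A|[E:K]$. For $a\in M\setminus\Sigma$, a decomposition group at $T=a$ is intransitive, hence proper. Therefore
$$\text{the splitting field of $f(a,X)$ over $EM$ has degree less than $|A|[E:K]$ over $M$.}\tag{2.1}$$

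Put $\Gamma=\mathrm{Gal}(E)$. Let $L\subseteq M$ be a finite extension of $K$, with basis $\omega_1,\dots,\omega_s$, and put $U=\mathrm{Gal}(LE)$. Representatives $\sigma_1=1,\dots,\sigma_s$ of $\Gamma/U$ induce the $s$ distinct $K$-embeddings of $L$. So the linear forms $u_i=\sum_j\sigma_i(\omega_j)T_j$ are algebraically independent over $\overline K$. Let $D$ be the Galois closure of $LE/E$. Then $\prod_i f(u_i,X)$ has group $A^s$ over $D(T_1,\dots,T_s)$.

Every separable Hilbert subset of $D^s$ contains one of $K^s$ [FJ, 12.2.3]. We may therefore specialize the $T_j$ in $K$, preserving this group [FJ, 13.1.1], so that $u_1$ becomes some $a\in L\setminus\Sigma$. Let $E_i$ be the splitting field of $f(\sigma_i a,X)$ over $\sigma_i(L)E$. Its degree over that field is at most $|A|$. It follows that all these degrees equal $|A|$, and that
$$\mathrm{Gal}(D)\longrightarrow\prod_{i=1}^s\mathrm{Gal}(E_i/\sigma_i(L)E)\quad\text{is surjective.}\tag{2.2}$$

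The extension $E_1/L$ is Galois of degree $|A|[E:K]$. By (2.1), the field $L'=E_1\cap M$ is strictly larger than $L$. Put $U'=\mathrm{Gal}(L'E)$. Then $1<[U:U']\le|A|$. Let $Q$ be the permutation group induced by $U$ on $U/U'$.

The fibre of $\Gamma/U'\to\Gamma/U$ over $\sigma_iU$ consists of embeddings of $L'E$ into $E_i$. By (2.2), $\mathrm{Gal}(D)$ induces the full product $Q^s$ on these $s$ fibres. So the group induced by $\Gamma$ on $\Gamma/U'$ is the full wreath product of $Q$ by the group induced on $\Gamma/U$.

Start with $L=K$ and iterate. This gives an epimorphism $\Gamma\to W$. All the fields $L$ lie in $N$, so it factors through $\mathrm{Gal}(NE/E)\cong\mathrm{Gal}(N/N\cap E)$. ∎

*Proof of (2) ⇒ (1).* The group $\mathrm{Gal}(KN/K)$ embeds in $\mathrm{Gal}(N/k)$. If (1) fails, a group $W$ as above is therefore a section of $\mathrm{Gal}(N/k)$, that is, a quotient of a subgroup.

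Since the degrees are bounded, some prime $p$ divides infinitely many $|Q_j|$. For those $j$, replace $Q_j$ by a subgroup of order $p$ and select an orbit of size $p$. For the other $j$, replace $Q_j$ by the trivial group and select one point. This exhibits the infinitely iterated wreath product $W_p$ of cyclic groups of order $p$ as a section of $W$.

The free pro-$p$ group of rank two embeds in $W_p$. Indeed, it acts faithfully on the coset tree of a chain of open normal subgroups with successive indices $p$ and trivial intersection. Free pro-$p$ groups are projective as profinite groups [FJ, §22.7], so one that occurs as a section also occurs as a subgroup. Thus (2) fails.

*Proof of (1) ⇒ (2).* If (2) fails, $\mathrm{Gal}(N/k)$ contains a free pro-$p$ group $P$ of countably infinite rank. Identify $P$ with the maximal pro-$p$ quotient of the free profinite group $\widehat F_\omega$.

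By the theorem of Lubotzky and van den Dries [FJ, 23.1.1], there is a pseudo algebraically closed field $K\supseteq N^P$ with $\mathrm{Gal}(K)\cong\widehat F_\omega$, such that restriction to $N$ is the given map onto $P$. Such a field is Hilbertian, by Roquette's theorem [FJ, 27.3.3].

Now $KN$ is the maximal pro-$p$ extension of $K$, so it has no cyclic extension of degree $p$. Every Hilbertian field has one [FJ, §16.3]. Hence $KN$ is not Hilbertian. ∎

## 3. Preliminaries for Theorem B

From now on, a *free group* means a free pro-$p$ group of finite rank at least two. We use the following standard facts [RZ]:

- Subgroups of a free group are free pro-$p$, and open subgroups are again free groups in our sense.
- The centralizer of a nontrivial element is procyclic.
- Nontrivial normal subgroups are not solvable, and any finitely many of them have nontrivial intersection.

We write $\Phi$ for the Frattini subgroup and $\gamma_t$ for the lower central series.

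**Lemma 3.1.** *Let $F$ be a free group, $N\ne1$ a normal subgroup, and $m\ge0$. There is an open subgroup of $F$ containing no subgroup $N'$ with both of these properties: $N'$ is the normal closure in $F$ of $m$ elements, and $N'\supseteq\gamma_t(N)$ for some $t$.*

*Proof.* Take $1\ne w\in N$, and let $U_0$ be the last term of the Frattini series of $F$ containing $w$. Extend $w$ to a basis $w,u,\dots$ of $U_0$. For a power $s$ of $p$, let $U$ be the kernel of the map $U_0\to\mathbb Z/s$ sending $u$ to $1$ and the other basis elements to $0$.

By Schreier's theorem, the elements $w_i=u^iwu^{-i}$, $0\le i<s$, are part of a basis of $U$. Let $\tau$ be a retraction of $U$ onto the free pro-$p$ group $F_s$ they generate. Then $\tau(N\cap U)=F_s$.

Suppose $N'\subseteq\Phi(U)$ has both properties. It is the normal closure in $U$ of $m[F:U]$ elements. Let $Q$ be the quotient of $F_s$ by $\tau(N')$ and the relations $w_i^p=1$. It is nilpotent and generated by finitely many elements of order $p$, hence finite. All its relations lie in $\Phi(F_s)$, so it needs $s$ generators. It has at most $(m[F:U_0]+1)s$ defining relations.

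By the Golod–Shafarevich theorem [Se], such a finite $p$-group needs more than $s^2/4$ relations. So $\Phi(U)$ has the required property when $s$ is large. ∎

A *coefficient ring* is a complete Noetherian local domain $\Lambda$ with finite residue field of characteristic $p$. From now on, $K$ denotes its fraction field. To *enlarge* $\Lambda$ is to replace it by its integral closure in a finite extension of $K$. By Nagata's theorem, the result is a normal coefficient ring, finite over $\Lambda$. Finitely generated $\Lambda$-modules carry their natural compact topology. Submodules are closed and linear maps are continuous.

A *representation over $\Lambda$* is a homomorphism $F\to\mathrm{GL}_n(K)$ whose entries are continuous maps into a finitely generated $\Lambda$-submodule of $K$. After enlarging $\Lambda$, this notion is preserved by change of basis, passage to subquotients, and composition with algebraic representations of the Zariski closure.

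Sections 4–6 prove the following statement.

**Theorem 3.2.** *A free group has no faithful representation over a coefficient ring.*

*Deduction of Theorem B.* It suffices to find one $w\neq1$ that works for all finite local rings $\Lambda$. Let $x,y$ be a basis of $F$ and put $q=p^n$. The subgroup $F'=\langle x^q,y^q\rangle$ is free on these two elements. Following [Zu], send them to the generic matrices
$$1+(X_{ij}),\quad 1+(Y_{ij})\ \in\ \mathrm{GL}_n(\mathbb Z_p[[X_{ij},Y_{ij}]]).$$
By Theorem 3.2, this representation has a kernel $J\ne1$. Choose $w\neq1$ in the $n!$-th derived subgroup of $J$.

Let $\rho:F\to\mathrm{GL}_n(\Lambda)$ be given. If $\Lambda$ has residue characteristic $p$, then $\rho(x^q)$ and $\rho(y^q)$ are residually trivial. So $\rho|_{F'}$ is a specialization of the generic representation, and it kills $w$.

Otherwise the finite $p$-group $\rho(F)$ embeds in $\mathrm{GL}_n$ of the residue field, and it is monomial over the algebraic closure. Its derived length is then at most $n!$, so again $\rho(w)=1$. ∎

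## 4. A minimal counterexample

Assume that Theorem 3.2 is false.

**Proposition 4.1.** *There are a free group $F$, a normal coefficient ring $\Lambda$, a split simple adjoint $K$-group $H\subseteq\mathrm{GL}_d$, and a faithful representation $F\to H(K)$ with Zariski dense image, such that the following hold for $\Lambda$ and all its enlargements.*

*(i) Given $0\ne a\in\Lambda$ and finitely many $f_j\in K[H]$ vanishing at $1$, there is $1\ne w\in F$ with $f_j(w)\in a\Lambda$ for all $j$.*

*(ii) Let $V$ be a nontrivial irreducible $H$-module. If the eigenvalues on $V$ of all elements of $F$ are integral over a closed subring $R'\subseteq\Lambda$, then $\Lambda$ is finite over $R'$.*

*Proof.* Let $n$ be the least degree of a faithful representation of any free group over any coefficient ring. Call a faithful representation *admissible* if it has degree $n$ and determinant $1$.

Admissible representations exist. Indeed, the determinant takes values in the principal units. After enlarging $\Lambda$, take $n$-th roots of its values on a basis, again among the principal units. Twisting by the inverse of the resulting character preserves faithfulness, since a free group has trivial centre.

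**Step 1.** *For admissible $\rho$, the identity component $G$ of the Zariski closure is almost simple and acts absolutely irreducibly.*

Pass to an open subgroup so that the closure is $G$. The intersection of the kernels of the composition factors is nilpotent, hence trivial. So one factor is faithful, and minimality of $n$ gives absolute irreducibility. Since $\det\rho=1$, the group $G$ is semisimple.

Write its simply connected cover as a product $G_1\times\dots\times G_s$ of almost simple groups. Then $\rho$ is a tensor product of nontrivial representations of the $G_i$. The group $F$ embeds in the adjoint group of some $G_i$. We claim that this embedding lifts to $G_i$. The corresponding tensor factor is then faithful on $F$, which forces $s=1$.

To construct the lift, enlarge $\Lambda$ and lift a basis of $F$ to $G_i(K)$. Let $\Delta$ be the abstract group generated by these lifts. Matrix coordinates on $G_i$ are integral over the coordinate ring of its adjoint group. So their values on $\Delta$ satisfy monic equations with coefficients in $e^{-1}\Lambda$, for one fixed $0\ne e\in\Lambda$. By normality, these values lie in $e^{-1}\Lambda$. The closure of $\Delta$ is therefore a profinite group mapping onto $F$. This map splits because $F$ is projective.

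**Step 2.** *The trace ring.*

For admissible $\rho$ over a normal $\Lambda$, let $R\subseteq\Lambda$ be the closed subring generated by the coefficients of the characteristic polynomials of all $\rho(x)$.

The coefficients of the characteristic polynomials of all monomials in finitely many generic matrices generate a finitely generated $\mathbb Z$-algebra. This algebra is the ring of matrix invariants [Do], to which [Ses] applies. Positive words in a basis are dense in $F$, so finitely many of our coefficients generate $R$ topologically. Hence $R$ is a coefficient ring.

Let $A$ be the $R$-span of $\rho(F)$. Choose a basis of $M_n(K)$ inside $\rho(F)$. The trace pairing with this basis embeds $A$ in $R^{n^2}$. Thus $A$ is finite over $R$, the map $F\to A$ is continuous, and $A\otimes_R\mathrm{Frac}(R)$ is central simple of degree $n$. By splitting this algebra, we may take $\Lambda$ to be an enlargement of $R$.

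Among all admissible representations of all free groups, choose one with $\dim R$ minimal.

**Step 3.** *For $0\ne a\in R$, the map $F\to(A/aA)^\times$ is not injective.*

We may assume $a$ is not a unit. The Noetherian ring $A/aA$ has finitely many minimal prime ideals, and their intersection is nilpotent. It suffices to show that $F\to(A/P)^\times$ has a nontrivial kernel for each prime $P\supseteq aA$. A sufficiently deep lower central term of the intersection of finitely many such kernels is then nontrivial and dies modulo $aA$.

Put $\mathfrak p=P\cap R\ne0$. The ring $A/P$ embeds in the finite-dimensional simple algebra $(A/P)\otimes\mathrm{Frac}(R/\mathfrak p)$. Hence it embeds as a spanning subring of some $M_l(\kappa)$, with $\kappa$ finite over $\mathrm{Frac}(R/\mathfrak p)$. Suppose that the resulting representation $\bar\rho$ of $F$ is faithful. Then $l\ge n$.

Choose finitely many $x_j\in F$ whose images span $M_l(\kappa)$, and indeterminates $t_j$. By Amitsur's formula [Am], the characteristic polynomial of $\sum t_j\rho(x_j)$ has coefficients in $R[t_j]$. Its reduction modulo $\mathfrak p$ annihilates $\sum t_j\bar\rho(x_j)$. This is a generic $l\times l$ matrix, so its minimal polynomial has degree $l$. Hence $l=n$, and the two characteristic polynomials agree modulo $\mathfrak p$.

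Any element of $F$ can be included among the $x_j$. So $\bar\rho$ is admissible with trace ring $R/\mathfrak p$, contradicting the minimality of $\dim R$.

**Step 4.** *Conclusion.*

Let $H$ be the adjoint group of $G$, and enlarge $\Lambda$ to split it. The open subgroup $F^\circ=\rho^{-1}(G)$ embeds in $H(K)$ with Zariski dense image. We verify (i) and (ii) for $F^\circ$.

Pulled back to $G$, the $f_j$ are polynomials without constant term in the entries of $\rho(w)-1$. The entries of elements of $A$ have a common denominator, and every nonzero ideal of $\Lambda$ meets $R$ nontrivially. So (i) follows from Step 3, since a nontrivial normal subgroup meets $F^\circ$ nontrivially.

For (ii), note that the weights of $V$ span the rational character space of a maximal torus of $G$. So for $x\in F$, some positive power of each eigenvalue of $\rho(x)$ is a product of eigenvalues on $V$ of elements of $F^\circ$. The finitely many chosen generators of $R$ are therefore integral over $R'$. The ring they generate over $R'$ is finite over $R'$, hence compact, hence contains $R$. Since $\Lambda$ is finite over $R$, it is finite over $R'$. ∎

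## 5. Scalars in the completed group algebra

Fix the data of Proposition 4.1. Every coset of $\Phi(F)$ is Zariski dense in $H$. So we may choose a regular semisimple $g\in F\setminus\Phi(F)$. Its centralizer in $F$ is the procyclic group it generates, and therefore
$$C_F(g)\cap[F,F]=1.\tag{5.1}$$
Enlarge $\Lambda$ to split the maximal torus containing $g$.

The ring $\mathbb Z_p[[F]]$ acts on $\mathfrak h=\operatorname{Lie}H$ through the adjoint action. Put
$$\delta=1-g\in\mathbb Z_p[[F]].$$
This element acts semisimply, and $\mathfrak r=\delta\mathfrak h$ is the sum of the root spaces.

Let $V_1,\dots,V_r$ be the nontrivial factors of an ascending composition series of the $H$-module $\mathfrak h$, in order of occurrence. They are absolutely irreducible. We use the following standard facts ([Hi], [Pi, §1], [St, §10]).

- We have $r=1$, except in types $B_l,C_l$ ($l\ge2$) and $F_4$ in characteristic $2$, and type $G_2$ in characteristic $3$. In those cases $r=2$. One factor carries the short roots and the other the long roots.
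- In the exceptional cases $B_2,F_4,G_2$ there is an isogeny $\varphi:H\to H$, defined over $\mathbb F_p$, whose square is Frobenius. The kernel of $d\varphi$ contains the short root spaces and no long root space. The pullback of the short factor by $\varphi$ is the long factor.

In these last three cases we choose the series through $\ker d\varphi$, so that $V_1$ is the short factor.

Let $B_i$ be the image of $\mathbb Z_p[[F]]$ in $\operatorname{End}V_i$. It lies in a finitely generated $\Lambda$-module, so its elements are integral over $\Lambda$. By Burnside's theorem it spans $\operatorname{End}V_i$ over $K$. Let $Z_i\subseteq\Lambda$ be its ring of scalar matrices, and put
$$K_i=\operatorname{Frac}Z_i,\qquad R_i=\Lambda\cap K_i.$$

**Lemma 5.1.**

*(a) The ring $R_i$ is a coefficient ring, and $\Lambda$ is finite over it.*

*(b) The algebra $K_iB_i$ is a central simple $K_i$-form of $\operatorname{End}V_i$. Characteristic polynomials of elements of $B_i$ have coefficients in $R_i$, and their traces generate $K_i$.*

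*(c) Every nonzero two-sided ideal $\mathfrak a$ of $B_i$ contains $aR_iB_i$ for some $0\ne a\in R_i$.*

*(d) For each such $\mathfrak a$ there is a nonzero ideal $\mathfrak c\subseteq R_i$ with this property: for every $\lambda\in\mathfrak c$, some $b\in\mathfrak a$ satisfies $\delta b=\lambda$ on $\delta V_i$.*

*Proof.* Drop the index on $V$ and $B$, and put $\nu=(\dim V)^2$. Let $\chi_b(T)$ be the characteristic polynomial of left multiplication by $b\in B$ on $\operatorname{End}V$. Let $R^0\subseteq\Lambda$ be the closed ring generated by the coefficients of all $\chi_b$, and put $K^0=\operatorname{Frac}R^0$. By Proposition 4.1(ii), $\Lambda$ is finite over $R^0$. By the Eakin–Nagata theorem, $R^0$ is Noetherian.

Consider the Capelli polynomial
$$f(a_1,\dots,a_\nu;u_0,\dots,u_\nu)=\sum_{\sigma\in S_\nu}\operatorname{sgn}(\sigma)\,u_0a_{\sigma(1)}u_1\cdots a_{\sigma(\nu)}u_\nu.$$
It is multilinear and does not vanish identically on $\operatorname{End}V$ [Ro]. So the closed additive span $\mathfrak f$ of its values on $B$ is a nonzero ideal of $B$. Since $f$ alternates in $\nu=\dim\operatorname{End}V$ variables,
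$$f\big((T-b)a_1,\dots,(T-b)a_\nu;u\big)=\chi_b(T)\,f(a_1,\dots,a_\nu;u).$$
Comparing coefficients gives $R^0\mathfrak f\subseteq\mathfrak f$.

The algebra $K^0B$ is finite-dimensional over $K^0$. It is prime, because it spans $\operatorname{End}V$, and so it is simple. Hence $1\in K^0\mathfrak f$, and $\mathfrak f$ contains some $0\ne s\in R^0$. We obtain
$$sR^0B\subseteq B.$$
In particular $R^0\subseteq R_i\subseteq\Lambda$, which proves (a).

The centre of $K^0B$ consists of scalars, and the last inclusion shows that it equals $K_i$. Thus $K^0B=K_iB$ is central simple over $K_i$, and the surjection $K_iB\otimes_{K_i}K\to\operatorname{End}V$ is an isomorphism. This gives the assertion on characteristic polynomials. For $\lambda\in Z_i$ and $b\in B$ of nonzero trace, $\lambda=\operatorname{tr}(\lambda b)/\operatorname{tr}(b)$. This proves (b).

For (c), simplicity gives $K^0\mathfrak a=K_iB$. The module $R_iB$ is finitely generated over $R^0$, so $s'R_iB\subseteq R^0\mathfrak a$ for some $0\neq s'\in R^0$. Take $a=ss'$.

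For (d), let $P\in R_i[T]$ be the characteristic polynomial of $\delta$ on $\delta V$. Then $P(0)\ne0$. Write $P(0)-P(T)=TQ(T)$. For $\mu\in R_i$, the element $b=a\mu Q(\delta)$ lies in $\mathfrak a$, and $\delta b=a\mu P(0)$ on $\delta V$. Take $\mathfrak c=aP(0)R_i$. ∎

**Proposition 5.2.** *Let $0\ne e\in\Lambda$. There are a Noetherian commutative ring $R$, finite ring homomorphisms $\iota_1,\dots,\iota_r:R\to\Lambda$, and nonzero $c_1,\dots,c_r\in\Lambda$ with*
$$e\mid c_1,\qquad c_1\mid c_r,\qquad c_r^5\mid c_1^9,$$
*such that for every $\lambda\in R$ some $b\in\mathbb Z_p[[F]]$ satisfies*
$$\delta b=c_i\,\iota_i(\lambda)\quad\text{on }\delta V_i,\qquad i=1,\dots,r.$$

*Proof.* If $r=1$, apply Lemma 5.1(d) to $\mathfrak a=B_1$. Take $R=R_1$ and any nonzero $c_1\in\mathfrak c\cap e\Lambda$. This already covers characteristic zero and all $p\ge5$.

Assume $r=2$, so that $\operatorname{char}K=p\in\{2,3\}$. Let $\Omega$ be an algebraic closure of $K$. Fix split $\mathbb F_p$-forms of $H$ and the $V_i$, so that field automorphisms of $\Omega$ act on $H(\Omega)$ compatibly with traces. The abstract group $H(\Omega)$ is simple, so it acts faithfully on each $V_i$. We use the following observation.

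$(*)$ *Two abstract homomorphisms $F\to H(\Omega)$ with Zariski dense images and the same character on $V_i$ are conjugate in $H(\Omega)$.*

Indeed, the two irreducible representations of $F$ are isomorphic, and an intertwiner normalizes the image of $H$. That image has type $B$, $C$, $F$ or $G$, so all its automorphisms as an algebraic group are inner. This proves $(*)$.

Let $\sigma$ be an automorphism of $\Omega$ fixing $K_1$. By $(*)$, it fixes the traces of elements of $F$ on $V_2$. It is $R_1$-linear, hence continuous on $\Lambda$. So it fixes all traces of elements of $B_2$, and hence fixes $K_2$. Thus $K_1K_2/K_1$ is purely inseparable. By symmetry, there is a power $q$ of $p$ such that
$$R_2^q\subseteq R_1,\qquad R_1^q\subseteq R_2.\tag{5.2}$$

Let $P_i$ be the kernel of $\mathbb Z_p[[F]]\to B_i$. We claim that neither is strictly contained in the other. Suppose $P_1\subsetneq P_2$. The image of $P_2$ in $B_1$ then contains $aR_1B_1$ for some $0\neq a\in R_1$. Choose a $K$-basis of $\operatorname{End}V_1$ inside $B_1$; it is also a $K_1$-basis of $K_1B_1$. By Proposition 4.1(i), there is $w\ne1$ such that the coordinates of $w-1$ in this basis lie in $a\Lambda\cap K_1=aR_1$. Then $w-1\in P_2$, contradicting faithfulness on $V_2$. The other inclusion is excluded in the same way.

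*Case 1: $P_1\ne P_2$.* The image of $P_2$ in $B_1$ and the image of $P_1$ in $B_2$ are nonzero. Lemma 5.1(d) gives ideals $\mathfrak c_1,\mathfrak c_2$ of scalars that can be realized independently on the two factors. Choose nonzero $a_i\in\mathfrak c_i\cap e\Lambda$. By (5.2),
$$c_1=c_2=(a_1a_2)^q\in\mathfrak c_1\cap\mathfrak c_2.$$
Take $R=R_1\times R_2$ with its two projections.

*Case 2: $P_1=P_2$.* This is the situation of Suzuki and Ree groups. The isomorphism $B_1\cong B_2$ extends to an isomorphism $\theta:K_1B_1\to K_2B_2$. It maps $K_1$ onto $K_2$ and respects characteristic polynomials.

By Lemma 5.1(c) and normality of $\Lambda$, the ring $R_i$ consists of those $\lambda\in K_i$ whose powers have a common denominator over $Z_i$. So $\theta(R_1)=R_2$. Extend $\theta|_{K_1}$ to an automorphism $\theta$ of $\Omega$. Since $\Lambda$ is finite over both $R_i$, this automorphism maps each finitely generated $\Lambda$-submodule of $\Omega$ continuously into another one.

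The element $\delta$ has equal ranks on $V_1$ and $V_2$. So there are equally many short and long roots, and $H$ has type $B_2$, $F_4$ or $G_2$. For $x\in F$,
$$\operatorname{tr}_{V_1}(\theta x)=\operatorname{tr}_{V_2}(x)=\operatorname{tr}_{V_1}(\varphi x).$$
By $(*)$, the maps $\theta$ and $\varphi$ are conjugate on $F$. They commute on $H(\Omega)$, so $\theta^2$ is conjugate on $F$ to $\varphi^2$, which is Frobenius. Taking traces, and using additivity and continuity, we get
$$\theta^2(\lambda)=\lambda^p\qquad(\lambda\in K_1).$$

Apply Lemma 5.1(d) to $\mathfrak a=B_1$, and choose $0\ne a\in\mathfrak c\cap e\Lambda$. After replacing $a$ by $a^q$, we have $\theta(a)\in R_1$ by (5.2). Put
$$c_1=a^5\theta(a)^3\in\mathfrak c,\qquad c_2=\theta(c_1)=a^{3p}\theta(a)^5.$$
The required divisibilities hold for $p=2$ and $p=3$. Take $R=R_1$, with $\iota_1$ the inclusion and $\iota_2=\theta$. Given $\lambda\in R$, choose $b$ with $\delta b\delta=c_1\lambda\delta$ on $V_1$. Applying $\theta$ gives $\delta b\delta=c_2\theta(\lambda)\delta$ on $V_2$. ∎

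## 6. Successive approximation along a conjugacy class

We now finish the proof of Theorem 3.2.

### 6.1. The filtration

Let $\mathcal A\subseteq M_d(K)$ be the ring of matrices preserving the $\Lambda$-span of $F\Lambda^d$. It contains $F$, is finite over $\Lambda$, and spans $M_d(K)$. The ring $\mathbb Z_p[[F]]$ acts $\Lambda$-linearly on $\mathcal A$ by conjugation, compatibly with its action on $\mathfrak h\subseteq M_d(K)$.

Write $\mathfrak r=\mathfrak r_1\oplus\mathfrak r_2$, where $\mathfrak r_i$ is the sum of the root spaces occurring in $V_i$. If $r=1$, put $\mathfrak r_2=0$, and below put $c_2=c_1$ and $\iota_2=\iota_1$. Choose a $K$-linear projection $\pi:M_d(K)\to\mathfrak r$. Choose also free $\Lambda$-modules $L_i\subseteq\mathfrak r_i\cap\mathcal A$ spanning $\mathfrak r_i$.

For $x\in F$ write
$$[x,g]=xgx^{-1}g^{-1}=1+Y(x).$$
These elements lie on the translated conjugacy class $\mathcal C=\{hgh^{-1}g^{-1}:h\in H\}$. This is a smooth $K$-variety of dimension $\dim\mathfrak r$. Its tangent space at $1$ contains $\delta\mathfrak h=\mathfrak r$, and therefore equals $\mathfrak r$.

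Thus every linear form vanishing on $\mathfrak r$ is the linear term of a polynomial vanishing on $\mathcal C-1$. In other words, on $\mathcal C-1$ the entries of $Y-\pi Y$ are fixed polynomials in the entries of $Y$, with no terms of degree less than two. Clearing denominators, we find a nonzero non-unit $e\in\Lambda$ such that
$$e\,\pi(\mathcal A)\subseteq L_1\oplus L_2,\tag{6.1}$$
$$Y(x)\in a\mathcal A\ \Longrightarrow\ e\big(Y(x)-\pi Y(x)\big)\in a^2\mathcal A\qquad(x\in F,\ a\in\Lambda).\tag{6.2}$$

Apply Proposition 5.2 to this $e$, and write $c=c_1$. Define
$$M_k=c^kL_1\oplus c^3c_2^kL_2,\qquad \mathcal A_k=\{Y\in c^k\mathcal A:\pi Y\in M_k\}.$$
These are decreasing sequences of $\Lambda$-modules, and $M_k\subseteq\mathcal A_k$ because $c\mid c_2$. Since $c_2^5\mid c^9$ and $9/5<2$, formula (6.1) gives
$$c^{2k-1}\mathcal A\subseteq\mathcal A_{k+2}\tag{6.3}$$
for all large $k$. We consider only such $k$.

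Dividing the two components by $c^k$ and $c^3c_2^k$ identifies every $M_k/M_{k+1}$ with
$$\overline M=L_1/cL_1\oplus L_2/c_2L_2.$$
Through $\iota_1$ and $\iota_2$, this is a Noetherian $R$-module.

**Lemma 6.1.** *Let $\lambda\in R$, and let $b$ be as in Proposition 5.2. Then $\delta bM_k\subseteq M_{k+1}$. The induced map $M_k/M_{k+1}\to M_{k+1}/M_{k+2}$ is multiplication by $\lambda$ on $\overline M$.*

*Proof.* The operator $b$ preserves the composition series of $\mathfrak h$, and $\delta$ has image $\mathfrak r$. So $\delta b$ acts on $\mathfrak r_1\cong\delta V_1$ as $c\,\iota_1(\lambda)$, and on $\mathfrak r/\mathfrak r_1$ as $c_2\iota_2(\lambda)$.

It remains to bound the off-diagonal term. If $u\in c^3c_2^kL_2$, then (6.1) gives
$$\delta bu\in c^3c_2^k(\mathcal A\cap\mathfrak r)\subseteq c^2c_2^k(L_1\oplus L_2).$$
So the $\mathfrak r_1$-component of $\delta bu$ lies in $c^{k+2}L_1\subseteq M_{k+2}$. ∎

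### 6.2. The correction step

Say that $x\in F$ has *level $k$* if $Y(x)\in\mathcal A_k$. Its *symbol* $\sigma_k(x)\in\overline M$ is then the class of $\pi Y(x)$ in $M_k/M_{k+1}$. For such $x$, (6.2) and (6.3) give
$$Y(x)-\pi Y(x)\in c^{2k-1}\mathcal A\subseteq\mathcal A_{k+2}.\tag{6.4}$$
In particular, if $\sigma_k(x)=0$, then $x$ has level $k+1$.

Put $F(k)=F\cap(1+c^k\mathcal A)$ for all $k\geq1$. These are normal subgroups with trivial intersection, and $[F(k),F(l)]\subseteq F(k+l)$.

**Lemma 6.2.** *Let $x_1,\dots,x_m$ have level $k$, let $x$ have level $k+1$, and let $\lambda_1,\dots,\lambda_m\in R$. The normal closure of the elements $[x_j,g]$ contains an element $y$ such that $yx$ has level $k+1$ and*
$$\sigma_{k+1}(yx)=\sigma_{k+1}(x)+\sum_j\lambda_j\sigma_k(x_j).$$

*Proof.* The map $z\mapsto z-1$ is a continuous $F$-equivariant homomorphism $F(k)\to c^k\mathcal A/c^{2k}\mathcal A$. The normal closure in question lies in $F(k)$, so its image is a $\mathbb Z_p[[F]]$-submodule. Let $b_j$ correspond to $\lambda_j$ in Proposition 5.2. The normal closure then contains an element
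$$y\equiv1+\sum_jb_jY(x_j)\pmod{c^{2k}\mathcal A}.$$
The identity $[yx,g]=y\,[x,g]\,gy^{-1}g^{-1}$ gives
$$Y(yx)\equiv Y(x)+\delta(y-1)\pmod{c^{2k}\mathcal A}.$$
Applying (6.4) to the $x_j$, we obtain
$$Y(yx)\equiv Y(x)+\sum_j\delta b_j\,\pi Y(x_j)\pmod{c^{2k-1}\mathcal A}.$$
The assertion follows from Lemma 6.1 and (6.3). ∎

### 6.3. The contradiction

Let $S_k\subseteq\overline M$ be the $R$-submodule generated by the symbols $\sigma_k(x)$ of all elements of level $k$. Lemma 6.2 with $x=1$ shows that $S_k\subseteq S_{k+1}$. Since $\overline M$ is Noetherian, there is $k_0$ with $S_k=S_{k_0}$ for all $k\ge k_0$. Choose symbols $s_1,\dots,s_m$ of elements of level $k_0$ that generate this module.

For each $k\ge k_0$ we choose elements $x_{k,1},\dots,x_{k,m}$ of level $k$ with symbols $s_1,\dots,s_m$. Let $N_k$ be the normal closure of the $m$ commutators $[x_{k,j},g]$. By Lemma 6.2 with $x=1$, these choices can be made inductively with $x_{k+1,j}\in N_k$. Thus
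$$N_{k+1}\subseteq N_k\subseteq F(k)\cap[F,F].$$

Suppose $x\in[F,F]$ has level $k+1$, where $k\ge k_0$. Its symbol is an $R$-linear combination of the $s_j$. By Lemma 6.2, some element of $N_kx$ has symbol zero, and hence has level $k+2$. Repeating with $N_{k+1},N_{k+2},\dots$, we find elements of arbitrarily high level in the coset $N_kx$. By compactness, this coset contains an element $x'$ with $Y(x')=0$. Then $x'\in C_F(g)\cap[F,F]$, so $x'=1$ by (5.1). Hence $x\in N_k$.

Finally, put $N=F(1)$. By Proposition 4.1(i), applied to the coordinates of $w-1$ in a basis of $M_d(K)$ contained in $\mathcal A$, we have $N\ne1$. Every element of $\gamma_{2k}(N)$ lies in $F(2k)\cap[F,F]$, and so has level $k+1$ by (6.3). Therefore
$$\gamma_{2k}(N)\subseteq N_k\subseteq F(k)\qquad(k\ge k_0).$$
Each $N_k$ is the normal closure of $m$ elements, with $m$ independent of $k$. Every open subgroup of $F$ contains $F(k)$ for large $k$. This contradicts Lemma 3.1.

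Theorem 3.2 follows, and with it Theorems B and C. ∎
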